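# Optimal regularity of rooftop envelopes and weak geodesics for big forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta$ be a big $(1,1)$-form, not necessarily closed, on a compact complex manifold. We show that the $\theta$-plurisubharmonic envelope inherits any modulus of semiconcavity of its obstacle. In particular, rooftop envelopes of $C^{1,1}$ functions are $C^{1,1}$ on the ample locus of every big class, with no nefness or rationality assumption. The same holds for envelopes with prescribed singularities, and fiberwise for the Dirichlet problem over a tube. Weak geodesics with possibly degenerate $C^{1,1}$ endpoints are shown to be jointly $C^{1,1}$ in space and time for $0<t<1$.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Hermitian manifold and $\theta$ a smooth real $(1,1)$-form. Write $dd^c=i\partial\bar\partial$ and
$$P_\theta(f)=\sup\{w\in \mathrm{PSH}(X,\theta): w\le f\}.$$
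Put $\Lambda^\alpha=C^{0,\alpha}$ for $0<\alpha\le1$ and $\Lambda^\alpha=C^{1,\alpha-1}$ for $1<\alpha\le2$. The norm $\|\cdot\|_\alpha$ is defined by a fixed finite atlas.

A *barrier* for $\theta$ is a $\theta$-psh function $\psi$ such that $\Omega=\{\psi>-\infty\}$ is open, $\psi$ is smooth on $\Omega$, and
$$\theta+dd^c\psi\ge\delta\omega\quad\text{on }\Omega$$
for some $\delta>0$. If $\theta>0$, constants are barriers and $\Omega=X$. Every big form has a barrier, by Demailly's regularization [De92]. If $\theta$ is closed and big, one can take $\Omega$ to be the ample locus [Bo, Theorem 3.17].

### Previous results

For a Kähler form $\theta$, Darvas and Rubinstein [DR, Theorem 2.5] proved that $P_\theta$ preserves Lipschitz continuity. For $f_0,f_1\in C^{1,1}$ they proved that the rooftop envelope $P_\theta(\min(f_0,f_1))$ has bounded Laplacian, and is $C^{1,1}$ if $[\theta]$ is integral. They also obtained a fiberwise Lipschitz bound for the Dirichlet problem over a tube [DR, Corollary 2.7]. The best results I know of in these directions are the following.

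* **Envelopes.** $C^{1,1}$ regularity holds in Kähler classes, including for finite rooftops (Tosatti [T]), and for Hermitian metrics (Chu–Zhou [CZ]). It holds on the ample locus for big line bundles (Berman [B1]) and for nef and big classes (Chu–Tosatti–Weinkove [CTW2]). For Hermitian metrics, Hölder continuity is also preserved (Lu–Phung–Tô [LPT]).
* **General big classes.** Here the known result is a local Laplacian bound, for finite rooftops of functions with bounded Laplacian. It is due to Di Nezza–Trapani [DT], who corrected and extended Berman–Demailly [BD]; see also the recent account in [DNR]. Guyett–McGowan [GM] recently proved smoothness on the ample locus for the nondegenerate Monge–Ampère equation.
* **Prescribed singularities.** Ross–Witt Nyström [RW] proved $C^{1,1}$ regularity for exponentially Hölder singularities in integral classes. McCleerey [M] treated transcendental classes, for analytic singularities and under a nefness assumption.
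* **Geodesics.** Joint $C^{1,1}$ regularity holds for smooth, strictly positive endpoints [CTW1], with an extension to singular Kähler metrics in nef and big classes [CM]. For degenerate endpoints there are fiberwise bounds on the Laplacian (He [H]) and, in integral classes, on the real Hessian (Berman [B2]).

### New results

Fix $0<\alpha\le2$. In Theorems A and C, $\psi$ is a barrier for $\theta$, lowered by a constant so that it lies below the data.

**Theorem A.** *Let $f=\inf_a f_a$, where $(f_a)$ is any nonempty family with $\|f_a\|_\alpha\le M$. Then $u=P_\theta(f)$ belongs to $\Lambda^\alpha_{\rm loc}(\Omega)$. If $\alpha=2$, then*
$$|\nabla u|+|\nabla^2u|\le C(1+M)\,e^{C(u-\psi)}\quad\text{a.e. on }\Omega, \tag{1}$$
*where $C$ depends only on $(X,\omega,\theta,\delta)$.*

For a quasi-psh function $\phi$, put
$$P_\theta[\phi](f)=\big(\sup\{w\in\mathrm{PSH}(X,\theta): w\le f,\ w\le\phi+O(1)\}\big)^*.$$

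**Theorem B.** *Let $\theta_0$ be a smooth real $(1,1)$-form, and let $\phi$ be $\theta_0$-psh with $e^\phi$ Hölder continuous. Suppose $\theta-\theta_0$ has a barrier $\psi_0$. For $f$ as in Theorem A, $P_\theta[\phi](f)$ is of class $\Lambda^\alpha_{\rm loc}$ on $\{\psi_0>-\infty,\ \phi>-\infty\}$.*

Let $K\subset\mathbb R^k$ be bounded, open and convex, and let $(f_t)_{t\in\partial K}$ be a uniformly bounded family of functions on $X$. As in [DR], the *Bremermann envelope* $u(t,z)$ is the supremum of all functions $w(\operatorname{Re}\tau,z)$ that are $\theta$-psh and bounded above on $(K+i\mathbb R^k)\times X$ and satisfy
$$\limsup_{t\to t_0}w(t,z)\le f_{t_0}(z)\qquad(t_0\in\partial K,\ z\in X).$$
We write $\theta$ also for its pullback to a product. For $K=(0,1)$, $\theta$ closed and continuous data, $u$ is the weak geodesic from $P_\theta(f_0)$ to $P_\theta(f_1)$.

**Theorem C.** *Suppose $\|f_t\|_\alpha\le M$ for all $t\in\partial K$. No regularity in $t$ is assumed.*

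*(i) Every slice $u(t,\cdot)$ belongs to $\Lambda^\alpha_{\rm loc}(\Omega)$, uniformly in $t\in K$. If $\alpha=2$, it satisfies (1).*

*(ii) If $K=(0,1)$, then $u\in\Lambda^\alpha_{\rm loc}((0,1)\times\Omega)$. If $\alpha=2$, then*
$$0\le u_{tt}\le \frac{C(1+M)\,e^{C(u-\psi)}}{t^2(1-t)^2}, \tag{2}$$
*where $C$ depends only on $(X,\omega,\theta,\delta)$ and a bound for $\sup|f_0|$ and $\sup|f_1|$.*

Theorem A gives $C^{1,1}$ regularity in all big classes, and for non-closed big forms. Theorem B removes integrality from the result of [RW], without assuming nefness or analytic singularities. To my knowledge, the range $1<\alpha<2$ and the time estimate (2) for degenerate endpoints are new even in Kähler classes. Theorem 3 below treats arbitrary moduli, and Section 6 discusses sharpness.

### Method

Bedford–Taylor [BT] and Berman [B1] bound second differences by moving a competitor along holomorphic vector fields. A general $X$ has none. We instead take a penalized supremum over all nearby pairs of points, and show that this preserves $\theta$-plurisubharmonicity with no loss of positivity. No Monge–Ampère equation is used.

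The three-point penalty is modelled on Ishii–Lions [IL]. The map $\ell$ below plays the role of the inverse of Demailly's holomorphic exponential [De94]. The weight $e^{B(u-\psi)}$ is familiar from the estimates of Yau and Tsuji, and its concave correction from Błocki's gradient estimate [Bł].

## 2. A three-point gauge

For $\beta=i\sum\beta_{j\bar k}dz_j\wedge d\bar z_k$ write $\beta[\xi]=\sum\beta_{j\bar k}\xi_j\bar\xi_k$, and put $|\xi|^2=\omega[\xi]$. We use two standard facts.

**(F1)** Let $\beta$ be a continuous real $(1,1)$-form on a connected complex manifold. An upper semicontinuous (usc) function $w\not\equiv-\infty$ is $\beta$-psh if and only if $\beta+dd^cq\ge0$ at each point where a $C^2$ function $q$ touches $w$ from above. In that case, for holomorphic $F$, the function $w\circ F$ is $F^*\beta$-psh or identically $-\infty$.

For $\beta=0$ see, for example, [EGZ]. The general case follows by adding a local smooth function $g$ with $\beta\le dd^cg\le\beta+\varepsilon\, dd^c|z|^2$ and letting $\varepsilon\to0$.

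**(F2)** Let $Y$ be a connected complex manifold. If $w\ge\psi$ is $\theta$-psh and bounded above on $Y\times\Omega$, its extension by upper limits is $\theta$-psh on $Y\times X$.

Indeed, $(1-\varepsilon)w+\varepsilon\psi$, extended by $-\infty$, is $\theta$-psh by (F1), and it increases to $w$ on $Y\times\Omega$ as $\varepsilon\downarrow0$. Note that upper bounds by usc functions persist under this extension.

Choose finitely many charts $\kappa_j$ covering $X$ and a subordinate partition of unity $\chi_j$. For $x$ near $z$ put
$$\ell_z(x)=\sum_j\chi_j(z)\,(d\kappa_j)_z^{-1}\big(\kappa_j(x)-\kappa_j(z)\big)\in T^{1,0}_zX .$$
This is smooth in $(x,z)$ and **holomorphic in $x$**. It vanishes at $x=z$, and its $x$-differential there is the identity.

Let $d$ be the distance of the metric $|\cdot|$. Fix $d_0>0$ so that $\ell$ is defined and $\frac12d(x,z)\le|\ell_z(x)|\le2d(x,z)$ when $d(x,z)<d_0$. For $m\in\{1,2\}$ and $x,y\in B(z,d_0)$ set
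$$r=r_m(x,y;z)=\left(\Big|\frac{\ell_z(x)-\ell_z(y)}2\Big|^{2m}+\Big|\frac{\ell_z(x)+\ell_z(y)}2\Big|^2\right)^{1/(2m)}.$$
Set $r=+\infty$ for all other triples. If $r\le1$, then
$$d(x,z),\ d(y,z)\le4r. \tag{3}$$

**Lemma 1.** *There are constants $0<r_0<\min(1,d_0/4)$ and $C_0$, depending only on $(X,\omega,\theta)$, with the following property. Let $0<r_m(x,y;z)\le r_0$, $\xi\in T_z^{1,0}X$ and $b\in\mathbb C$. Then there is a holomorphic germ $\zeta\mapsto(x(\zeta),y(\zeta),z(\zeta))$ through $(x,y,z)$, with $z'(0)=\xi$, such that at $\zeta=0$*
$$\partial_\zeta\log r=b,\qquad \partial_\zeta\partial_{\bar\zeta}\log r\le C_0(|\xi|^2+r^2|b|^2), \tag{4}$$
$$\tfrac12\big(\theta[x']+\theta[y']\big)-\theta[\xi]\le C_0\,r^m(|\xi|^2+|b|^2). \tag{5}$$

*Proof.* Cover $X$ by finitely many compact sets, each contained in a chart, and work with $z$ near one of them. In coordinates,
$$\ell_z(z+h)=h+Q_z(h)+O(|h|^3),$$
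with $Q_z$ holomorphic and homogeneous of degree two in $h$.

For $(e_1,e_2)$ in the compact set $\{|e_1|^{2m}+|e_2|^2=1\}$ (Euclidean norms) and small $\lambda\in\mathbb C$, put
$$x_\pm(z,\lambda)=z\pm\lambda e_1+\lambda^me_2 .$$
The functions $\ell_z(x_\pm)$ are holomorphic in $\lambda$. Their difference vanishes at $\lambda=0$, and their sum vanishes there to order at least $m$. Hence
$$\ell_z(x_+)-\ell_z(x_-)=2\lambda V_1,\qquad \ell_z(x_+)+\ell_z(x_-)=2\lambda^mV_2,$$
where $V_1,V_2$ are smooth in $(z,\lambda,e_1,e_2)$ by Cauchy's formula.

At $\lambda=0$, the pair $(V_1,V_2)$ equals $(e_1,e_2)$ if $m=1$, and $(e_1,e_2+Q_z(e_1))$ if $m=2$. In both cases it is nonzero. By compactness, for $|\lambda|$ below a uniform constant,
$$\log r_m(x_+,x_-;z)=\log|\lambda|+g(z,\lambda), \tag{6}$$
where $g=\frac1{2m}\log(|V_1|^{2m}+|V_2|^2)$ is bounded in $C^2$, uniformly in $(e_1,e_2)$.

By (3), every triple with small $r>0$ can be written as $(x_+,x_-,z)$ with $\lambda>0$ small. Then (6) gives
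$$r_m(x,y;z)\asymp\lambda\asymp|x-y|+|x+y-2z|^{1/m}. \tag{7}$$

For $a\in\mathbb C$ put $z(\zeta)=z+\zeta\xi$ and $\lambda(\zeta)=\lambda e^{a\zeta}$. Let $x(\zeta)$ and $y(\zeta)$ be $x_+$ and $x_-$ evaluated at $(z(\zeta),\lambda(\zeta))$. By (6), at $\zeta=0$,
$$\partial_\zeta\log r=a\big(\tfrac12+\lambda\,\partial_\lambda g\big)+\partial_zg(\xi).$$
If $r_0$ is small, then $|\lambda\,\partial_\lambda g|\le\frac14$. So we can make this expression equal to $b$, with $|a|\le C(|b|+|\xi|)$.

Since $\log|\lambda(\zeta)|$ is harmonic, $\partial_\zeta\partial_{\bar\zeta}\log r$ is the Levi form of $g$ on the vector $(\xi,a\lambda)$. This proves (4).

Finally,
$$x'=\xi+a(\lambda e_1+m\lambda^me_2),\qquad y'=\xi+a(-\lambda e_1+m\lambda^me_2).$$
Fix $z,\xi,a,e_1,e_2$ and regard the left side of (5) as a function of real $\lambda$. It vanishes at $0$, and its first two derivatives are $O(|\xi|^2+|a|^2)$. If $m=2$ it is even, because $\lambda\mapsto-\lambda$ exchanges $(x,x')$ and $(y,y')$. Taylor's formula and (7) give (5). ∎

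A *modulus* is a continuous nondecreasing function $\mu:[0,\infty)\to[0,\infty)$ with $\mu(0)=0$. We say that $f:X\to\mathbb R$ has *$m$-modulus $\mu$* if
$$\tfrac12(f(x)+f(y))-f(z)\le\mu(r_m(x,y;z))\quad\text{whenever } r_m\le r_0 .$$
Taking $x=y$ shows that such an $f$ is continuous. The condition is one-sided, and it is preserved by adding constants and by taking finite-valued infima of arbitrary families.

If $\|f\|_\alpha\le M$ and $m=\lceil\alpha\rceil$, then $f$ has $m$-modulus $CMs^\alpha$. For $\alpha\le1$ this follows from (3). For $\alpha>1$, comparison with the coordinate midpoint of $x$ and $y$ bounds the left side by $CM(|x-y|^\alpha+|x+y-2z|)$, and (7) applies.

## 3. A transform that preserves $\theta$-plurisubharmonicity

Fix $m\in\{1,2\}$, a barrier $\psi$, and constants
$$B\ge\max(1,\,2C_0/\delta),\qquad A\ge\max\big(1/r_0,\ 2C_0(B+1)^2\big). \tag{8}$$
For $\rho\ge0$ put $R(\rho)=A(1+\rho)e^{B\rho}$ and $\gamma=\log R$. Then
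$$B\le\gamma'\le B+1,\qquad\gamma''=-(1+\rho)^{-2},\qquad R\ge A(1+\rho)^2\ge1. \tag{9}$$

Let $\mu$ be a modulus that is smooth on $(0,\infty)$. Put
$$\nu(s)=\mu(s)+\frac{s^m}{1-s}\quad(0\le s<1),\qquad\nu(s)=+\infty\quad(s\ge1).$$
Note that $s\nu'(s)\ge s^m$ for $0<s<1$.

Let $Y$ be a point or a domain in $\mathbb C^k$. Let $w\ge\psi$ be $\theta$-psh and bounded above on $Y\times X$. Call a number $c\ge\psi(z)$ *admissible* at $(\tau,z)\in Y\times\Omega$ if
$$\tfrac12\big(w(\tau,x)+w(\tau,y)\big)\le c+\nu\big(R(c-\psi(z))\,r_m(x,y;z)\big)\quad\text{for all }x,y\in X. \tag{10}$$
Only triples with $r_m<1/A\le r_0$ matter in (10).

The right side is increasing in $c$, and continuous as a function with values in $(-\infty,+\infty]$. The number $\sup w$ is admissible. So the admissible numbers form a closed half-line, and we define $Sw(\tau,z)$ to be its left endpoint. Taking $x=y=z$ gives
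$$w\le Sw\le\sup w.$$

**Proposition 2.** *$Sw$ is $\theta$-psh on $Y\times\Omega$. Hence it extends to $Y\times X$ by (F2).*

*Proof.* **Semicontinuity and extremal pairs.** Let $H(\tau,z,c)$ be the supremum over $(x,y)\in X^2$ of the left side of (10) minus the right side. This difference is usc in all variables and $X^2$ is compact. So the supremum is attained and $H$ is usc. Also, $H$ is finite and strictly decreasing in $c$.

If $c>Sw(\tau,z)$, then $H(\tau,z,c)<0$. This persists at nearby points, so $Sw$ is usc.

If $c=Sw(\tau,z)>w(\tau,z)$, then $H(\tau,z,c')>0$ for $c'$ slightly below $c$. Upper semicontinuity gives $H(\tau,z,c)=0$. So equality holds in (10) for some pair $(x,y)$, and necessarily $(x,y)\ne(z,z)$.

**The Levi form.** Let a $C^2$ function $q$ touch $Sw$ from above at $(\tau_0,z_0)$. Let $\Xi=(\xi_0,\xi)$ be a $(1,0)$-vector there. By (F1) we must show that
$$T:=\theta[\xi]+dd^cq[\Xi]\ge0 .$$
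If $Sw=w$ at this point, then $q$ also touches $w$ from above and we are done. Otherwise choose a pair $(x_0,y_0)\neq(z_0,z_0)$ giving equality in (10).

Put $\rho=q-\psi$ and $L=\gamma(\rho)+\log r$. The barrier inequality gives
$$dd^c\rho[\Xi]\le T-\delta|\xi|^2. \tag{11}$$
Since $q\ge Sw$, the value $q(\tau,z)$ is admissible near $(\tau_0,z_0)$. Thus
$$\tfrac12\big(w(\tau,x)+w(\tau,y)\big)\le q(\tau,z)+\nu(e^{L}), \tag{12}$$
with equality at $(\tau_0,x_0,y_0,z_0)$. At that point $s:=e^L=Rr$ lies in $(0,1)$.

Let $p=\partial\rho(\Xi)$. Take the germ of Lemma 1 with
$$b=-\gamma'(\rho)\,p,$$
and put $\tau(\zeta)=\tau_0+\zeta\xi_0$. By this choice, $\partial_\zeta L=0$ at $\zeta=0$. Therefore, at $\zeta=0$,
$$\partial_\zeta\partial_{\bar\zeta}\,\nu(e^L)=\kappa\,\partial_\zeta\partial_{\bar\zeta}L,\qquad\text{where }\kappa:=s\nu'(s)\ge R^mr^m .$$

Along the germ, the left side of (12) is subharmonic relative to $\frac12(x^*\theta+y^*\theta)$. The right side is $C^2$ and touches it from above at $0$. By (F1), followed by (4), (5), (9) and (11),
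$$\begin{aligned}
0&\le\tfrac12\big(\theta[x']+\theta[y']\big)+dd^cq[\Xi]+\kappa\,\partial_\zeta\partial_{\bar\zeta}L\\
&\le T+C_0r^m(|\xi|^2+|b|^2)
+\kappa\Big(\gamma'\,(T-\delta|\xi|^2)-\frac{|p|^2}{(1+\rho)^2}+C_0|\xi|^2+C_0r^2|b|^2\Big).
\end{aligned}$$
Now $r^m\le\kappa/R\le\kappa$, $r^2\le1/R$ and $|b|\le(B+1)|p|$. Hence
$$0\le(1+\kappa\gamma')\,T+\kappa(2C_0-B\delta)|\xi|^2+\kappa\Big(\frac{2C_0(B+1)^2}{R}-\frac1{(1+\rho)^2}\Big)|p|^2 .$$
The last two terms are nonpositive by (8) and (9). So $T\ge0$. ∎

We can now prove the main estimate. The constants $A$ and $B$ do not depend on the modulus.

**Theorem 3.** *Let $\mu$ be any modulus. Suppose the data $f$, or $f_t$ for all $t\in\partial K$, have $m$-modulus $\mu$ and lie above $\psi$. Let $u$ be one of the following functions on $X$:*

*(a) $P_\theta(f)$;*

*(b) $P_\theta[\phi](f)$, where $\phi\le0$, $e^\phi$ is Hölder of exponent $\beta\le1$, and $\psi\le(1+\varepsilon)\phi$ for some $\varepsilon>0$ with $B\varepsilon\beta\ge1$;*

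*(c) a slice of the Bremermann envelope.*

*Then $u$ is continuous and $\theta$-psh on $\Omega$. For $x,y,z\in\Omega$,*
$$\tfrac12(u(x)+u(y))-u(z)\le\mu(s)+2s^m\quad\text{whenever }\ s:=R\big(u(z)-\psi(z)\big)\,r_m(x,y;z)\le\tfrac12 . \tag{13}$$

*Proof.* We may assume that $\mu$ is smooth on $(0,\infty)$. Indeed, replace $\mu(s)$ by the average of $\mu(\lambda s)$ against a smooth probability density on $1\le\lambda\le1+1/j$, and let $j\to\infty$ at the end.

In each case the family $\mathcal F$ of competitors contains $\psi$, is closed under maxima, and is uniformly bounded above. In case (c) the bound follows from convexity in $t$. We claim that
$$w\in\mathcal F,\ w\ge\psi\quad\Longrightarrow\quad Sw\in\mathcal F .$$

(a) If $w\le f$, then $c=f(z)$ is admissible, because $R\ge1$ and $\nu\ge\mu$. So $Sw\le f$.

(b) As in (a), $Sw\le f$. Suppose $w\le\phi+C_w$ with $C_w\ge0$, and let $C_\phi$ be the Hölder constant of $e^\phi$. For $z\in\Omega$ put
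$$c=\phi(z)+C_w+\log(1+4C_\phi).$$
Then $c-\psi(z)\ge-\varepsilon\phi(z)\ge0$. If $R(c-\psi(z))\,r<1$, then (3) gives $d(x,z)\le4e^{B\varepsilon\phi(z)}$. Hence $d(x,z)^\beta\le4e^{\phi(z)}$, and so
$$\phi(x)\le\phi(z)+\log(1+4C_\phi).$$
The same holds for $y$. Thus $w(x),w(y)\le c$, so $c$ is admissible and $Sw\le\phi+O(1)$.

(c) The function $Sw$ is bounded above and independent of $\operatorname{Im}\tau$. Fix $t_0\in\partial K$ and $\varepsilon>0$. Since $f_{t_0}$ is continuous, Hartogs' lemma gives $w(t,\cdot)\le f_{t_0}+\varepsilon$ on $X$ for all $t\in K$ near $t_0$. As in (a), $Sw(t,\cdot)\le f_{t_0}+\varepsilon$ for these $t$. This proves the claim.

Let $\tilde u=\sup\mathcal F$, without regularization, and suppress $\tau$ from the notation. For $w_1,w_2\in\mathcal F$ put $w=\max(w_1,w_2,\psi)$. By the claim, $Sw\le\tilde u$, so $\tilde u(z)$ is admissible for $w$. In particular
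$$\tfrac12(w_1(x)+w_2(y))\le\tilde u(z)+\nu\big(R(\tilde u(z)-\psi(z))\,r\big).$$
Taking suprema over $w_1$ and $w_2$ gives (13) for $\tilde u$.

The weight $R(\tilde u-\psi)$ is locally bounded on $\Omega$. So (13) with $x=y$ shows that $\tilde u$ is continuous in $z\in\Omega$. There it equals its usc regularization in $z$, and hence is $\theta$-psh. ∎

## 4. Proofs of Theorems A, B and C(i)

Write $D_hu(z)=u(z+h)+u(z-h)-2u(z)$. For subharmonic functions, a one-sided bound on $D_hu$ suffices.

**Lemma 4.** *Let $1<\alpha\le2$. Let $u$ be continuous on an open subset of $\mathbb C^n$, with $u+C|z|^2$ subharmonic. If $D_hu\le C|h|^\alpha$ for small $h$, locally uniformly, then $u\in\Lambda^\alpha_{\rm loc}$. The bounds depend only on these local constants and on local bounds for $|u|$.*

*Proof.* After adding $C|z|^2$ we may assume that $u$ is subharmonic. On the ball $|h|\le1$, the function $h\mapsto D_{\varepsilon h}u(z)$ has nonnegative mean and is at most $C\varepsilon^\alpha$. So its $L^1$ norm is $O(\varepsilon^\alpha)$.

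Let $u_\varepsilon$ be the mollification of $u$ by a radial kernel supported in the ball of radius $\varepsilon$. The kernel is even, and its second derivatives are even with integral zero. Therefore
$$|u_\varepsilon-u|\le C\varepsilon^\alpha,\qquad|\nabla^2u_\varepsilon|\le C\varepsilon^{\alpha-2}.$$
For $\alpha=2$ this finishes the proof.

For $\alpha<2$, interpolation gives $|\nabla(u_\varepsilon-u_{\varepsilon/2})|\le C\varepsilon^{\alpha-1}$. Summing dyadically shows that $u\in C^1$ and $|\nabla u-\nabla u_\varepsilon|\le C\varepsilon^{\alpha-1}$. Taking $\varepsilon=|z-z'|$ gives $|\nabla u(z)-\nabla u(z')|\le C|z-z'|^{\alpha-1}$. ∎

**Proof of Theorems A and C(i).** Apply Theorem 3 with $m=\lceil\alpha\rceil$, $\mu(s)=CMs^\alpha$, and equality in (8). The weight $R=R(u-\psi)$ is locally bounded on $\Omega$, uniformly in $t$ in the case of Theorem C.

If $\alpha\le1$, take $x=y$ in (13). If $\alpha>1$, take $x=z+h$ and $y=z-h$ in a chart, and apply (7) and Lemma 4. In both cases $u\in\Lambda^\alpha_{\rm loc}(\Omega)$.

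Now let $\alpha=2$. Taking $x=y$ in (13) gives $|\nabla u|\le C(1+M)R^2$. At a point where $u$ is twice differentiable, (13) and (7) bound the coordinate Hessian from above:
$$D^2u(h,h)\le C(1+M)R^2|h|^2 .$$
The corresponding lower bound follows from
$$D^2u(h,h)+D^2u(ih,ih)=4\,dd^cu[h]\ge-C|h|^2.$$
Since $R\le Ae^{(B+1)(u-\psi)}$, this proves (1). ∎

**Proof of Theorem B.** Normalize $\phi,\psi_0\le0$, and put $\Omega=\{\psi_0>-\infty,\ \phi>-\infty\}$. The function $\psi_1=\psi_0+(1+\varepsilon)\phi$ is continuous on $\Omega$. For small $\varepsilon,\delta>0$,
$$\theta+dd^c\psi_1=(\theta-\theta_0+dd^c\psi_0)+(1+\varepsilon)(\theta_0+dd^c\phi)-\varepsilon\theta_0\ge2\delta\omega\quad\text{on }\Omega.$$

We use Richberg's theorem ([R]; see also [De92]). It says that a continuous quasi-psh function on a complex manifold can be uniformly approximated by smooth functions, with arbitrarily small loss in a continuous lower bound for its complex Hessian. So there is $\psi\in C^\infty(\Omega)$ with $\psi\le\psi_1$ and $\theta+dd^c\psi\ge\delta\omega$.

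Extend $\psi$ by $-\infty$. It is then usc, and so it is a barrier by (F1). It satisfies $\psi\le(1+\varepsilon)\phi$. Lower it by a constant so that $\psi\le f$, and choose $B$ large. Theorem 3(b) applies, and we conclude as in the preceding proof. ∎

## 5. Regularity in time: proof of Theorem C(ii)

First let $\alpha=2$.

**Step 1: preliminary bounds.** The function $u$ is convex in $t$, and
$$\psi\le u\le(1-t)f_0+tf_1.$$
Together with part (i), this shows that $u$ is continuous on $(0,1)\times\Omega$. Hence it is $\theta$-psh there as a function of $(\tau,z)$, where $t=\operatorname{Re}\tau$.

Let $N\ge\sup|f_0|,\sup|f_1|$, and let $V=P_\theta(0)$, which is continuous on $\Omega$ by Theorem 3. The function $V-N$ is a competitor, and every slice of a competitor is at most $V+N$. So $V-N\le u\le V+N$.

By (1), there are constants $B_1>0$ and $M_1=C(1+M)$ such that, for every $t$,
$$\theta+dd^c_zu(t,\cdot)\le E\,\omega,\qquad E:=M_1e^{B_1(V-N-\psi)}\le M_1e^{B_1(u-\psi)}. \tag{14}$$
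The function $E$ is continuous on $\Omega$ and independent of $t$.

**Step 2: a competitor obtained by averaging in time.** Let $\chi$ be a smooth even probability density supported in $[-1,1]$ and nonincreasing on $[0,1]$. Put $\chi_1(\sigma)=\int_\sigma^\infty\sigma'\chi(\sigma')\,d\sigma'$. Then $0\le\chi_1\le\chi$. For $0<h<\min(t,1-t)$ define the continuous functions
$$I(t,z,h)=\int u(t+h\sigma,z)\chi(\sigma)\,d\sigma,\qquad J(t,z,h)=h^{-2}\int u(t+h\sigma,z)\chi_1''(\sigma)\,d\sigma .$$
By convexity, $I$ is nondecreasing in $h$ and $J\ge0$. Also $I\le(1-t)f_0+tf_1$.

Let $\eta=t(1-t)$. Fix $0<\lambda\le\frac12$ and put
$$h(t,\rho)=\lambda\,\eta\, e^{-B_1\rho},\qquad\kappa=4\lambda^2M_1/\delta .$$
Let $W(t,z)$ be the least $c\ge u(t,z)$ such that
$$I\big(t,z,h(t,c-\psi(z))\big)\le c+\kappa\,(c-\psi(z)). \tag{15}$$
The left side minus the right side is continuous, and strictly decreasing in $c$. It follows that $W$ is usc, that $u\le W\le(1-t)f_0+tf_1$, and that equality holds in (15) for $c=W$ wherever $W>u$.

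**Step 3: $W$ is $\theta$-psh.** Let a $C^2$ function $q(\tau,z)$ touch $W$ from above at some point. As before, we may assume $W>u$ there. Put
$$\rho=q-\psi,\qquad h=h(t,\rho),\qquad G=I(t,z,h).$$
Near the point we have $\rho\ge u-\psi\ge0$, and $q+\kappa\rho$ touches $G$ from above. We claim that near the point, in the sense of currents,
$$\theta+dd^cG\ge-B_1h^2J\,dd^c\rho-4\lambda^2M_1\,\omega. \tag{16}$$

Suppose first that $u$ is smooth. Since $u$ is $\theta$-psh, the Hermitian form
$$\mathcal Q(a,\xi)=u_{tt}|a|^2+2\operatorname{Re}\Big(\bar a\sum_ju_{tz_j}\xi_j\Big)+(\theta+dd_z^cu)[\xi]$$
is nonnegative. For a vector $\Xi=(\xi_0,\xi)$ write $p=\partial t(\Xi)$ and $p'=\partial h(\Xi)$. Integration by parts gives
$$J=\int u_{tt}\,\chi_1\,d\sigma,\qquad\int u_t\,\sigma\chi\,d\sigma=hJ,$$
where derivatives of $u$ are evaluated at $(t+h\sigma,z)$. Hence
$$(\theta+dd^cG)[\Xi]=\int \mathcal Q(p+\sigma p',\xi)\,\chi\,d\sigma+J\,h\,dd^ch[\Xi]. \tag{17}$$

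Put $\varepsilon=4h^2/\eta^2=4\lambda^2e^{-2B_1\rho}\le1$. From $\mathcal Q(a,0)\le2\mathcal Q(a,\xi)+2\mathcal Q(0,\xi)$ and (14) we get
$$\mathcal Q(a,\xi)\ge\varepsilon \mathcal Q(a,\xi)\ge\tfrac\varepsilon2\,u_{tt}|a|^2-\varepsilon E|\xi|^2 .$$
Now use first $\chi\ge\chi_1$, and then $|p+\sigma p'|^2\ge\frac12|p|^2-|p'|^2$. This shows that the integral in (17) is at least
$$J\Big(\frac{h^2}{\eta^2}|p|^2-\frac12|p'|^2\Big)-\varepsilon E|\xi|^2 .$$
On the other hand, $(\log\eta)''\ge-\eta^{-2}$, so
$$h\,dd^ch[\Xi]=|p'|^2+h^2\,dd^c\log h[\Xi]\ge|p'|^2-\frac{h^2}{\eta^2}|p|^2-B_1h^2\,dd^c\rho[\Xi].$$
By (14), $\varepsilon E\le4\lambda^2M_1$. Inserting these bounds in (17) gives (16).

For general $u$, mollify $u$ and $\theta$ in $(t,z)$ in a chart, keeping the function $h$ fixed. The mollified form $\mathcal Q$ is still nonnegative, and the first inequality in (14) holds with $E+o(1)$. The corresponding $G$, $J$ and $\theta$ converge locally uniformly. So (16) passes to the limit.

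The right side of (16) is a continuous form, so (F1) applies at the touching point. With $T=\theta[\xi]+dd^cq[\Xi]$, it gives
$$T+(\kappa+B_1h^2J)\,dd^c\rho[\Xi]\ge-4\lambda^2M_1|\xi|^2=-\kappa\delta|\xi|^2 .$$
As in (11), $dd^c\rho[\Xi]\le T-\delta|\xi|^2$. Therefore $(1+\kappa+B_1h^2J)\,T\ge0$, and $W$ is $\theta$-psh.

**Step 4: conclusion.** By (F2), $W$ extends to a competitor. So $W=u$ on $(0,1)\times\Omega$, and (15) holds with $c=u$ for every $0<\lambda\le\frac12$. Writing now $\rho=u-\psi$, this says
$$\frac{I(t,z,h)-u(t,z)}{h^2}\le\frac{4M_1\,\rho\, e^{2B_1\rho}}{\delta\,\eta^2}\qquad\text{for }0<h\le\tfrac12\eta e^{-B_1\rho}.$$
As $h\to0$, the left side tends to $\frac12\big(\int\sigma^2\chi\big)u_{tt}$ in the sense of distributions. This proves (2).

The second derivatives in $z$ are locally bounded by (1). The mixed derivatives $u_{tz_j}$ are then locally bounded too, by the Cauchy–Schwarz inequality for the mollified forms $\mathcal Q\ge0$. Hence $u\in C^{1,1}_{\rm loc}((0,1)\times\Omega)$.

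**The case $\alpha<2$.** For $\alpha\le1$, the statement follows from part (i) and convexity in $t$.

For $1<\alpha<2$, mollify the data to obtain $f_i^\varepsilon$ with
$$|f_i^\varepsilon-f_i|\le C\varepsilon^\alpha,\qquad\|f_i^\varepsilon\|_2\le C\varepsilon^{\alpha-2}.$$
Lower $\psi$ so that it lies below all these functions. The corresponding envelopes satisfy $|u^\varepsilon-u|\le C\varepsilon^\alpha$. Since (1) and (2) are linear in $1+M$, the full Hessian of $u^\varepsilon$ is locally $O(\varepsilon^{\alpha-2})$. Taking $\varepsilon=|h|$ gives $|D_hu|\le C|h|^\alpha$ for small space-time increments $h$, and Lemma 4 applies. ∎

## 6. Sharpness

**The exponent.** An $\omega$-psh obstacle is its own envelope, so $\Lambda^\alpha$ cannot be improved in Theorem A. Even for smooth obstacles the envelope need not be $C^2$ [B1, Example 5.2].

**The weight in (1) must be exponential.** Let $\pi:X\to\mathbb P^2$ be the blow-up of a point. Let $\mathsf s$ be the canonical section of the line bundle of the exceptional divisor. Choose a metric on this bundle whose curvature $\Theta$ makes $\pi^*\omega_{FS}-\varepsilon\Theta$ Kähler for some $0<\varepsilon<\frac12$, and put $\theta=\pi^*\omega_{FS}+\Theta$.

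Every positive current in $[\theta]$ contains the exceptional divisor, so $u=P_\theta(0)=\log|\mathsf s|^2+O(1)$. The function $\psi=(1+\varepsilon)\log|\mathsf s|^2-C$ is a barrier. A bound $|\nabla u|\le Ce^{u-\psi}=O(|\mathsf s|^{-2\varepsilon})$ would make $u$ bounded, which it is not. So no subexponential weight works.

**The time estimate cannot be uniform up to $t=0$.** On $\mathbb P^1$ put $x=\log|z|^2$, $\varphi_1=\log(1+e^x)$ and $\theta=dd^c\varphi_1$. Let $\varphi_0$ equal $0$ for $x\le0$, $x^2/2$ for $0\le x\le1$, and $x-\frac12$ for $x\ge1$. The endpoints $f_i=\varphi_i-\varphi_1$ are $\theta$-psh and $C^{1,1}$ on $\mathbb P^1$.

The Legendre transform linearizes toric geodesics (see [DR, §3.1]), so
$$u+\varphi_1=\sup_{0\le p\le1}\Big\{px-(1-t)\frac{p^2}2-t\big(p\log p+(1-p)\log(1-p)\big)\Big\}.$$
For $0<t<1$, each $p\in(0,1)$ is the maximizer for exactly one $x$. Differentiating there gives
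$$u_{tt}=\frac{\big(\log\frac p{1-p}-p\big)^2}{1-t+\frac t{p(1-p)}} .$$
At $p=t$ this is asymptotic to $\frac12(\log t)^2$ as $t\to0$. So for degenerate $C^{1,1}$ endpoints, joint $C^{1,1}$ regularity fails on $[0,1]\times X$, and the open interval in Theorem C(ii) is necessary. I do not claim that the rate $t^{-2}$ in (2) is optimal.
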